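\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,geometry,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\sw}{\mathsf w}
\newcommand{\G}{\mathcal G}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=4pt
\title[The ternary correction for long times]{The ternary correction to the Boltzmann equation for hard spheres, for long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Newtonian hard spheres of diameter $\e$ in $\R^3$, in the Boltzmann--Grad scaling. On every time interval on which the Boltzmann solution $f$ is regular, however long, we prove that the one-particle density equals $f+\e g+O(\e^{8/7})$ in $L^1$. The correction $g$ is driven by the Enskog term and by the three-body collision operator of Choh and Uhlenbeck. This identifies the ternary operator produced by Newton's laws and gives the exact rate in the long-time derivation of the Boltzmann equation. It also determines the mean of the Gaussian fluctuations around $f$. No smallness is assumed.
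\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Boltzmann equation
\begin{equation}\label{be}
\partial_tf+v\cdot\nabla_xf=Q(f,f)
\end{equation}
accounts only for collisions of two particles. For about $\e^{-2}$ hard spheres of diameter $\e$ in $\R^3$, it describes the limit $\e\to0$, in which the volume fraction, of order $\e$, disappears. At positive density, encounters of three particles have to be included. Ampatzoglou and Pavlovi\'c \cite{ap21,ap20} model them by a cubic operator, derived from a system in which triples interact by a rule of their own. The resulting binary-ternary equation, intended as a toy model of a non-ideal gas, has been studied in \cite{agpt,hxx}. Here we address the question behind that model: which ternary operator is produced by ordinary hard-sphere dynamics, and for how long is it valid?

There is a classical formal answer. Following Bogoliubov \cite{bog}, Choh and Uhlenbeck \cite{cu} obtained
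\begin{equation}\label{cue}
\partial_tf+v\cdot\nabla_xf=Q(f,f)+\e\,Q_E(f,f)+\e\,K(f).
\end{equation}
The Enskog term $Q_E$ comes from the distance between the centers of two colliding spheres. The cubic operator $K$ is built from the scattering of three spheres. Both are defined in Section \ref{s:not}; see \cite{seg,vbe} for their role in the theory of dense gases. The formal argument assumes that correlations are functionals of $f$ that can be expanded in powers of the density. This assumption is known to fail at the next order, where a logarithm appears \cite{ko,dc}.

The rigorous theory concerns the leading term. Lanford \cite{lan} derived \eqref{be} for a fraction of the mean free time. Rates of convergence were obtained in \cite{gst,ps}, and Denlinger \cite{den} showed, under natural hypotheses, that the error cannot be $o(\e)$. Deng, Hani and Ma \cite{dhm} extended the derivation to the whole lifespan of a regular solution, with error $\e^\theta$ for a small $\theta>0$; see \cite{oa1,djw} for short-range potentials. Gaussian fluctuations were established for short times in \cite{bgss}, and on the whole lifespan in \cite{oa2}. These central limit theorems are centered at the exact, unknown, mean. The reason is that in dimension three the fluctuations have size $\e$, which is also the size of the correction in \eqref{cue}. We know of no published derivation of this correction from Newton's laws.

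Our main result (Theorem \ref{main}) justifies \eqref{cue}, to first order in $\e$, on the whole regular lifespan of the Boltzmann solution. The length of the time interval is the main difficulty. Lanford's series diverges, no bound on the correlation functions that is uniform in $\e$ is available, and all errors must be $o(\e)$. The proof has two phases.
\begin{enumerate}
\item Phase 1: an expansion that is valid for long times, up to an error smaller than every power of $\e$ (Sections \ref{s:hist}--\ref{s:valid}).
\item Phase 2: identification of its terms of order $\e$ (Section \ref{s:ident}).
\end{enumerate}

From \cite{dhm} we take the strategy of cutting time into layers, of expanding only the part of the state that differs from $f$, and of truncating at logarithmic sizes that grow from one layer to the next. We use none of the estimates of that paper. Two devices take their place.
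\begin{enumerate}
\item The first is an expansion that keeps the true dynamics among particles that have already touched. Recollisions then never have to be counted. Each particle crossing from one layer to the next costs a constant, and it is enough to gain a small constant for it.
\item The second is an averaging over Galilean boosts of entire collision trees. It supplies this gain (Proposition \ref{key}), as well as the sharp bounds of Phase 2 (Lemma \ref{pair}).
\end{enumerate}
Correlation errors, and the treatment of many recollisions in chronological order, go back to Pulvirenti and Simonella \cite{ps}. The integration over relative translations in Lemma \ref{near} is that of \cite{bgss,bgss2}. For backward clusters, see \cite{apst}.

\subsection*{Organization of the paper.}
Section \ref{s:not} contains the notation and the results. In Section \ref{s:three} we estimate three-body encounters. Section \ref{s:hist} sets up the expansion, Section \ref{s:many} bounds its terms with many particles, and Section \ref{s:valid} proves that it is valid. The main theorem is proved in Section \ref{s:ident}. Three auxiliary lemmas are collected in the Appendix.

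\section{Notation and main results}\label{s:not}

\subsection{Vocabulary}
We write $z=(x,v)\in\R^6$, $\mu=\e^{-2}$ and $\Lambda=\log(1/\e)$.

\subsection*{The particle system}
Let $D_N$ be the set of configurations with $|x_i-x_j|\ge\e$ for all $i\ne j$. At time zero the gas has the grand canonical law
\[
\PP(N,dz_1\cdots dz_N)=\frac1{\mathcal Z}\frac{\mu^N}{N!}\,\mathbf 1_{D_N}\prod_{i=1}^Nf_0(z_i)\,dz_i .
\]
It then evolves by free flight and elastic collisions. The rescaled correlation functions are defined by
\[
\int F_m(t)\,\phi=\mu^{-m}\,\mathbb E_\PP\sum_{i_1,\dots,i_m\text{ distinct}}\phi\big(z_{i_1}(t),\dots,z_{i_m}(t)\big).
\]
They vanish outside $D_m$. Directly from the definition,
\begin{equation}\label{init}
F_m(0)=\mathbf 1_{D_m}f_0^{\otimes m}\;\PP\big(\text{no center lies in any of the balls }B(x_i,\e),\ i\le m\big).
\end{equation}

\subsection*{The binary operators}
For $\omega\in\mathbb S^2$ and $w\in\R^3$, set
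\[
\tilde v=v+(w\cdot\omega)_+\,\omega,\qquad \tilde v_*=v+w-(w\cdot\omega)_+\,\omega,
\]
and
\begin{align*}
Q^\e(f,h)(x,v)&=\int(w\cdot\omega)\,f(x,\tilde v)\,h(x+\e\omega,\tilde v_*)\,d\omega\,dw,\\
Q_E(f,h)(x,v)&=\int(w\cdot\omega)\,f(x,\tilde v)\,\omega\cdot\nabla_xh(x,\tilde v_*)\,d\omega\,dw.
\end{align*}
Then $Q=Q^0$ is the hard-sphere Boltzmann operator.

\subsection*{The ternary operator}
Consider three spheres of diameter one, and a function $h=h(v)$. For $I\subset\{1,2,3\}$, run the configuration backward in time, letting the spheres in $I$ collide with each other while the others move freely. Let $v_1^I,v_2^I,v_3^I$ be the velocities in the remote past. Put $\Phi_I=h(v_1^I)h(v_2^I)h(v_3^I)$, with $\Phi_I=0$ if two spheres of $I$ overlap initially. The Choh--Uhlenbeck operator is
\begin{equation}\label{K}
K(h)(v)=\int(w\cdot\omega)\int_{\R^6}\big(\Phi_{123}-\Phi_{13}-\Phi_{23}+\Phi_\emptyset\big)\big((0,\tilde v),(\omega,\tilde v_*),z_3\big)\,dz_3\,d\omega\,dw .
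\end{equation}
The integral converges by Lemma \ref{flux}. On a function of $(t,x,v)$, the operator $K$ acts at fixed $(t,x)$.

\subsection{Main results}
Let $T>0$ be arbitrary. Throughout, $f\ge0$ is a classical solution of \eqref{be} on $[0,T]$, with data $f_0$, such that for some $C_0,\beta>0$,
\begin{equation}\label{hyp}
|\partial_x^\alpha f(t,x,v)|\le C_0\,e^{-|x|-2\beta|v|^2},\qquad |\alpha|\le2,\quad 0\le t\le T.
\end{equation}
Let $\rho_0=\int f_0\,dv$, and let $g$ be the solution, given by Lemma \ref{lin}, of
\begin{equation}\label{g}
\begin{cases}
\partial_tg+v\cdot\nabla_xg=Q(f,g)+Q(g,f)+Q_E(f,f)+K(f),\\
g(0)=-\frac{4\pi}3\rho_0f_0 .
\end{cases}
\end{equation}
Thus $f+\e g$ solves \eqref{cue} up to $O(\e^2)$.

\begin{theorem}\label{main}
There are $C,\e_0>0$, depending only on $T,C_0,\beta$, such that for $\e\le\e_0$,
\[
\sup_{0\le t\le T}\|F_1(t)-f(t)-\e g(t)\|_{L^1(\R^6)}\le C\e^{8/7}.
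\]
\end{theorem}

Since $\int F_1$ and $\int f$ are constant in time, the theorem gives $\int g(t)=-\frac{4\pi}3\int\rho_0^2$. Hence, if $f_0\not\equiv0$, the distance $\|F_1(t)-f(t)\|_{L^1}$ is exactly of order $\e$ for every $t\le T$.

For the second consequence, let $\pi_t(\phi)=\mu^{-1}\sum_i\phi(z_i(t))$, and assume in addition that $f_0$ is a smooth probability density. The main theorem of the preprint \cite{oa2} then applies. It states that, for $\phi\in C_c^\infty(\R^6)$, the variables $\sqrt\mu\,(\pi_t(\phi)-\mathbb E_\PP\pi_t(\phi))$ converge in finite-dimensional distributions to the centered Gaussian solution $Y_t(\phi)$ of the fluctuating Boltzmann equation. As $\sqrt\mu=1/\e$, we obtain the following.

\begin{corollary}
Under these assumptions, in the sense of finite-dimensional distributions on $[0,T]$,
\[
\sqrt\mu\,\Big(\pi_t(\phi)-\int f(t)\phi\Big)\longrightarrow Y_t(\phi)+\int g(t)\phi .
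\]
\end{corollary}

\begin{remark}
The exponent $8/7$ is not meant to be optimal. The formal theory \cite{ko,dc} predicts a remainder of order $\e^2\log(1/\e)$, which we do not prove.
\end{remark}

Below, $c$ and $C$ denote positive constants independent of $\e$, and $\e$ is always small enough.

\section{Three-body estimates}\label{s:three}

From now on trajectories are followed backward in time. A \emph{creation} on a particle $(x,v)$, with parameters $(\omega,w)$, replaces it by $(x,\tilde v)$ and adjoins a new particle $(x+\e\omega,\tilde v_*)$. The old particle is the \emph{parent}. The creation is a \emph{gain} if $w\cdot\omega>0$. In all cases the two particles then move apart. A \emph{contact} occurs when two particles are at distance at most $\e$, except for a new particle and its parent at the instant of creation.

Start two particles with $x_2-x_1=\e\omega$ and $v_2-v_1=w$, where $w\cdot\omega<0$. After a time $u>0$, create particle $3$ on $i\in\{1,2\}$ with parameters $(\omega_1,w_1)$. On the data $\xi=(\omega,w,i,u,\omega_1,w_1)$ we use the measure
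\[
d\nu=|w\cdot\omega|\,|w_1\cdot\omega_1|\,d\omega\,dw\,du\,d\omega_1\,dw_1 .
\]
Let $e(\xi)$ be the kinetic energy of the triple in its center of mass frame. After time $u$ the motion can be continued along straight lines or, if there is no overlap, by the hard-sphere flow. Let $\mathcal E_r$ be the set of $\xi$ for which one of these two continuations has a contact at a positive time that is at least $r$.

\begin{lemma}\label{tail}
For $r\ge0$ and $R\ge1$, we have $\nu(\mathcal E_r\cap\{e\le R^2\})\le CR^C\e\min\{1,\e/r\}$.
\end{lemma}

\begin{proof}
Consider first straight lines. The contact is between the particle of $\{1,2\}\setminus\{i\}$ and one of $i,3$, at a time $s\ge\max\{r,u\}$. Fix all variables but $w$. The relative position of these two particles is $\pm sw$ plus a $CR$-Lipschitz path that does not depend on $w$. By Lemma \ref{tube}, the possible $w$ have measure at most $CR^3\min\{1,\e/\max\{r,u\}\}^2$. Integration in $u$ gives the bound. This settles the case $r\le\e$ as well, since the two continuations have the same first contact.

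Now consider the hard-sphere flow. Put $s_0=0$ and $s_1=u$, and let $s_2<\dots<s_p$ be the later collision times. By Lemma \ref{coll}, $p\le p_0$ for an absolute constant $p_0$. If $s_p\ge r$, then $s_{j+2}-s_j\ge r/p_0$ for some $0\le j\le p-2$. The case $j=0$ has just been treated.

Let $j\ge1$. The same pair cannot collide twice in a row. After relabeling, the events at times $s_j$ and $s_{j+1}$ therefore define new data $\xi'$. These have the same $e$, and their straight continuation has a contact at time $s_{j+2}-s_j$. It remains to compare the measures of $\xi$ and $\xi'$.

The relative position of particles $1$ and $2$ at time $u$ is $\e\omega-uw$, and its volume element is $\e^2|w\cdot\omega|\,d\omega\,du$. Hence $\e^4\nu$ is the flux measure of the collision configuration at time $u$, modulo translations and boosts. The map from one collision to the next is invertible and preserves the flux measure. So $\xi\mapsto\xi'$ preserves $\nu$ locally and has bounded multiplicity. The bound for straight lines, applied to $\xi'$, completes the proof.
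\end{proof}

\begin{lemma}\label{flux}
Let $\e=1$ and $|h|\le e^{-b|v|^2}$. Then \eqref{K} converges absolutely, $|K(h)|\le C_be^{-b|v|^2/2}$, and
\begin{equation}\label{Kflux}
K(h)(v)=\int(w\cdot\omega)\sum_{i=1}^2\int_0^\infty\!\!\int(w_1\cdot\omega_1)\,(\Phi_{123}-\Phi_{i3})\,d\omega_1\,dw_1\,du\,d\omega\,dw .
\end{equation}
Here particles $1,2$ start from $(0,\tilde v),(\omega,\tilde v_*)$, and particle $3$ is created on $i$ at time $u$. If we restrict to $u\le U$ and take the velocities at time $U\ge1$ instead of in the remote past, then \eqref{Kflux} changes by at most $C_bU^{-1}e^{-b|v|^2/2}$. The same bounds hold for the trilinear version of $K$.
\end{lemma}

\begin{proof}
The difference $\Phi_{123}-\Phi_{i3}$ vanishes outside $\mathcal E_0$, and the truncation affects it only on $\mathcal E_U$. By conservation of energy, it is bounded by $2e^{-b|v|^2/2}e^{-be/2}$. The bounds for \eqref{Kflux} follow from Lemma \ref{tail}, summed over dyadic $R$.

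To prove the identity, move the three particles backward along straight lines and follow the value of $\Phi_{123}-\Phi_{13}-\Phi_{23}+\Phi_\emptyset$. For almost every $v_3$, it is zero at large times. It changes only when particle $3$ crosses the unit sphere around some $i\in\{1,2\}$, and then the outer value minus the inner value is $\Phi_{123}-\Phi_{i3}$. The initial value is therefore the sum of these differences over entries, minus their sum over exits. Entries correspond to $w_1\cdot\omega_1>0$, and $dx_3=|w_1\cdot\omega_1|\,du\,d\omega_1$. Integration in $z_3$ gives \eqref{Kflux} and the absolute convergence of \eqref{K}.
\end{proof}

\section{Collision histories}\label{s:hist}

\subsection{The hierarchy}
We use the correlation functions of $\PP$, and also those of the restriction of $\PP$ to an event. The function of order zero is the total mass. Since energy is conserved, the $N$-particle density at any time up to $T$ is at most $\frac{(C\mu)^N}{N!}\prod_ie^{-|x_i|-\beta|v_i|^2}$. For measurable densities with such a bound, the BBGKY hierarchy holds along almost every trajectory $Z(t)$ of $m$ spheres:
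\[
\frac d{dt}F_m(t,Z(t))=\sum_{i=1}^m\mathcal C_iF_{m+1}(t,Z(t)).
\]
Here $\mathcal C_i$ integrates, against $(w\cdot\omega)\,d\omega\,dw$, the value at the configuration obtained by a creation on $i$. This is proved in \cite{sim} for a box. States with bounded positions and energy do not reach the walls of a large box, and monotone convergence gives the whole space. As usual, grazing and multiple collisions form null sets and are ignored.

For disjoint sets of labels $H$ and $J$, define
\[
G_{H,J}=\sum_{I\subset H}(-1)^{|H\setminus I|}\,F_{I\cup J}\prod_{i\in H\setminus I}f(z_i).
\]
We call the particles of $H$ \emph{open} and those of $J$ \emph{full}. Symbolically, an open particle carries $F-f$ and a full one carries $F$. In particular $G_{\{1\},\emptyset}=F_1-f$, and
\begin{equation}\label{split}
G_{H\cup\{i\},J}=G_{H,J\cup\{i\}}-f(z_i)\,G_{H,J}.
\end{equation}

Let the full particles follow the hard-sphere flow and the open ones move freely. As long as no open particle has a contact, this is the correct flow for every term of $G_{H,J}$. Label the new particle by $*$, and put $\Delta=Q^\e(f,f)-Q(f,f)$. Along this flow,
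\begin{equation}\label{hier}
\begin{aligned}
\frac d{dt}G_{H,J}={}&\sum_{i\in J}\mathcal C_iG_{H,J\cup\{*\}}+\sum_{i\in H}\Delta(z_i)\,G_{H\setminus\{i\},J}\\
&+\sum_{i\in H}\mathcal C_i\Big[G_{H\cup\{*\},J}+f(z_*)G_{H,J}+f(z_i)G_{(H\setminus\{i\})\cup\{*\},J}\Big].
\end{aligned}
\end{equation}
Indeed, an open particle $i$ contributes $\mathcal C_iG_{H\setminus\{i\},J\cup\{i,*\}}-Q(f,f)(z_i)G_{H\setminus\{i\},J}$. Apply \eqref{split} to $i$ and $*$, after the creation. Of the four resulting terms, the one containing $f(z_i)f(z_*)$ gives $Q^\e(f,f)$. By \eqref{hyp}, the functions $f$, $\partial_tf$ and $\Delta/\e$ are bounded by $Ce^{-|x|-\beta|v|^2}$.

\subsection{The rules}
Fix $t\le T$ and divide $[0,t]$ into $L$ equal \emph{layers}, with boundaries $t_j=jt/L$. The constant $L$ is chosen in Lemma \ref{weight}. Backward time is denoted by $s$. A \emph{history} starts from one particle, the \emph{root}, at a boundary. It records the successive terms selected when \eqref{split} and \eqref{hier} are iterated. A particle replaced by a factor $\pm f$ or $\Delta$ is \emph{dead}. Open and full particles are \emph{living}. The rules are as follows.
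\begin{enumerate}[label=(R\arabic*)]
\item A creation on a full particle gives two full particles.
\item A creation on an open particle gives two open particles, or one open particle and one dead particle, with a factor $f$.
\item An open particle may die with a factor $\Delta$. We call this a \emph{defect}.
\item An open particle in contact with a living particle becomes full, or dies with a factor $-f$.
\item At a \emph{check time}, each full particle becomes open, or dies with a factor $f$.
\end{enumerate}
Each creation carries the factor $(w\cdot\omega)\,ds\,d\omega\,dw$, and each defect is integrated over its time. If two full particles overlap, the history has value zero.

The check times are the boundaries $t_j>0$ after the start, and one extra time which matters only in Section \ref{s:ident}. If the root is open, let $V$ be the first creation giving two open particles, and let $s_V$ be its time. Put $\delta_*=\e^{5/6}$, and let $s_*$ be the multiple of $\delta_*$ in $(s_V+2\delta_*,s_V+3\delta_*]$. Then $s_*$ is a check time if at most one creation occurs in $(s_V,s_*]$.

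In Section \ref{s:valid} we also allow \emph{stops}. At a stop, which happens at a creation prescribed by a rule depending on the past, every open particle is treated as in (R4). A pending extra check is then omitted.

The \emph{weight} $\sw$ is the product of all the factors, with Lebesgue measure on the root. A history is \emph{complete} if it is followed until physical time zero, and then $\sw$ includes the final value $G_{H,J}(0)$. For a \emph{partial} history, the final value is not included.

For a complete history we use the following notation.
\begin{itemize}
\item $n$ is the number of creations.
\item $E$ is the sum of the squared speeds of all $n+1$ particles, dead or not, and $S=n+E$. At every time, the squared speeds of the particles present add up to at most $E$.
\item $k\ge1$ is the largest number of living particles at the start or just after (R5) at a boundary.
\item $\zeta=\e^{d_1+d_2}$. Here $d_1$ is the number of defects, and $d_2$ is the largest number of open particles at time zero with mutual distances greater than $2\e$.
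\end{itemize}
Open particles are at least $\e$ apart, so $d_2$ is at least $1/125$ of their number at time zero.

\subsection{A dominating probability}
Define a random history, with law $\QQ$, as follows. The root has density proportional to $e^{-|x|-\beta|v|^2/2}$. On a living particle of velocity $v$, creations occur at the rate
\[
\kappa\,|w\cdot\omega|\,e^{-\beta|v+w|^2/2}\,d\omega\,dw .
\]
Each open particle has a defect at rate one. All alternatives in the rules are chosen uniformly at random. The process ends if two full particles overlap.

\begin{lemma}\label{weight}
There are $\kappa,L,C_1,c>0$, depending only on $T,C_0,\beta$, such that on complete histories,
\[
|\sw|\le C_1^k\,\zeta\,e^{-cS}\,\QQ .
\]
\end{lemma}

\begin{proof}
By \eqref{init}, $|G_{H,J}(0)|$ is at most $f_0^{\otimes(H\cup J)}$ times the probability that every ball $B(x_i,\e)$, $i\in H$, contains a center. Among these balls, $d_2$ are disjoint. Since $F_m(0)\le f_0^{\otimes m}$, the probability is at most $(C\mu\e^3)^{d_2}=(C\e)^{d_2}$.

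Each particle contributes exactly one Gaussian factor, and the root travels a distance at most $T\sqrt E$. If $x$ is the initial position of the root, the density of $|\sw|$ is thus at most
\[
C^{n+1}\zeta\,e^{-|x|+T\sqrt E-\beta E}\prod_i|w_i\cdot\omega_i|.
\]
In a layer with $n'$ creations, at most $k+n'$ particles are living at any time. So the discrete choices of a history have probability at least $C^{-n-Lk}$, and the density of $\QQ$ is at least
\[
C^{-n-Lk}\kappa^ne^{-|x|-\beta E/2}\exp\Big(-C\kappa\int\sum_{\text{living}}(1+|v_j|)\,ds\Big)\prod_i|w_i\cdot\omega_i| .
\]
The constants $C$ do not depend on $\kappa\ge1$ or on $L$. Choose $\kappa$ so large that the factors $C^n\kappa^{-n}$ in the quotient are at most $e^{-2n}$. Next, $C\kappa(1+|v|)\le\frac\beta{4T}|v|^2+C'$. The integral in the exponential, with its coefficient, is therefore at most $\frac\beta4E+C'\frac TL(Lk+n)$. Taking $L\ge C'T$ gives the claim.
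\end{proof}

\subsection{Types}\label{types}
Let dead particles continue along straight lines. A particle that dies by (R3), by (R4) or at a stop has been open, and has had no effect on the others, since its last creation or check time. We call it \emph{inert} from that earlier time on. Other dead particles are inert from their death. The particles that are not inert follow the hard-sphere flow, and a particle becomes inert only at a creation in which it takes part, or at a check time.

The \emph{type} of a history lists the parents, the gains, the extra check time, and the creation or check time at which each particle becomes inert. There are at most $\e^{-1}(m+L+3)^{3m+1}$ types with $m$ creations. The type, the root and the parameters $(s_i,\omega_i,w_i)$ determine all trajectories. For each type, the $\QQ$-density of the parameters, given the root, is at most
\begin{equation}\label{dens}
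C^m\prod_{i=1}^m|w_i\cdot\omega_i| .
\end{equation}

Fix a type and a time $s$, and let $Z$ be the configuration of all $m+1$ particles at time $s$. The flow preserves Lebesgue measure, and $\e^2|w\cdot\omega|\,d\omega\,dw$ is the flux through a collision surface. Hence, locally,
\begin{equation}\label{jac}
dz\prod_{i=1}^m|w_i\cdot\omega_i|\,ds_i\,d\omega_i\,dw_i=\mu^m\,dZ .
\end{equation}
To recover the parameters from $Z$, run the particles forward in physical time. The only missing information is, for each particle, at which of its encounters with its parent it was created. Once these $m$ \emph{indices} are given, the map to $Z$ is injective.

\begin{lemma}\label{crude}
Let $a\ge2$. Consider the partial histories with at most $\Lambda^a$ creations that end at a given boundary. The image of $|\sw|$ under the map to the final configuration of living particles has density at most $\exp(\Lambda^{4a})$.
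\end{lemma}

\begin{proof}
Put $m=\Lambda^a$. By Lemma \ref{coll}, the trajectories consist of at most $\exp(Cm^2\log m)$ straight pieces. So there are at most $\exp(Cm^3\log m)$ choices of type, indices and alternatives. Apply \eqref{jac}, and integrate out the dead particles using their factors $Ce^{-|x|-\beta|v|^2}$. This costs at most $(C\mu)^m$ more.
\end{proof}

\section{Histories with many contacts}\label{s:many}

In this section, contacts are counted between all particles, living or dead. The \emph{family} of a particle consists of that particle, its \emph{founder}, and all its descendants.

Fix $A,B\ge1$ and an integer $k\le\Lambda^A$. Until Corollary \ref{sum}, this $k$ is a parameter, and all events are intersected with $\{S\le Bk\}$. There are then at most $Bk$ creations, and all speeds are at most $R=\sqrt{Bk}$. Constants may depend on $A$ and $B$. Factors such as $(CR)^{Cn}$ or $n^{Cn}$ are bounded by $\Lambda^{Ck}$.

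Put $\delta=\e^{3/4}$. Let $\mathcal N(s)$ be the number of particles that have another particle within distance $\delta$ at time $s$.

\begin{lemma}\label{near}
For every $s$ and every integer $q\ge1$, we have $\QQ(\mathcal N(s)\ge2q)\le\e^{-1}\Lambda^{Ck}\e^{q/8}$.
\end{lemma}

\begin{proof}
By translation invariance we may take the position of the root uniform in a unit ball. Fix the type of the history up to time $s$, with $m$ creations. Fix dyadic numbers $\eta_i\le2R$ with $\eta_i\le|w_i\cdot\omega_i|<2\eta_i$. We bound the probability in two ways. Direct integration of \eqref{dens} gives
\begin{equation}\label{b1}
\Lambda^{Ck}\prod_i\eta_i^2 .
\end{equation}

For the second bound we use \eqref{jac}. In defining the $i$-th index, we count only encounters with normal relative speed at least $\eta_i$. By Lemma \ref{coll}, applied between successive creations and check times, every velocity has total variation at most $\Lambda^C$. The distance between two particles is convex in time wherever their velocities are constant, so its derivative also has total variation at most $\Lambda^C$. Between two of the counted encounters, this derivative goes from at most $-\eta_i$ to at least $0$. The $i$-th index thus takes at most $\Lambda^C/\eta_i$ values.

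Fix the indices. We bound the volume of the resulting set of configurations $Z$. The pairs at distance at most $\delta$ contain a forest with $q$ edges. Fix one, and regard its $m+1-q$ components, including single particles, as groups. Run the particles forward in physical time, and merge two groups when two of their members first come within distance $\e$. Every particle meets its parent, so there are $m-q$ mergers. Fix the ordered list of pairs responsible for them. All these choices cost $\Lambda^{Ck}$.

Given the type and the indices, each group evolves on its own until it merges. Use as coordinates the velocities, the relative positions along the $q$ edges, the relative translation of the two groups in each merger, and one global translation. The global translation ranges over a unit ball. Integrate over the relative translations, starting with the last merger. Each time, two given $R$-Lipschitz paths must be brought within distance $\e$ of each other, which confines the translation to a volume at most $CR\e^2$. Each edge gives $C\delta^3$. The second bound is therefore
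\begin{equation}\label{b2}
\Lambda^{Ck}\,\mu^m\e^{2(m-q)}\delta^{3q}\prod_i\eta_i^{-1}=\Lambda^{Ck}\e^{q/4}\prod_i\eta_i^{-1}.
\end{equation}
The geometric mean of \eqref{b1} and \eqref{b2} is summable over the $\eta_i$. Summing over types completes the proof.
\end{proof}

Call a particle other than the root \emph{charged} if some member of its family has a contact.

\begin{proposition}\label{key}
For every $\theta>0$ there is $k_0$ such that, for $\e$ small and $k_0\le k\le\Lambda^A$,
\[
\QQ\big(S\le Bk\ \text{ and at least }k/2\text{ particles are charged}\big)\le\theta^k .
\]
\end{proposition}

\begin{proof}
We call an event \emph{negligible} if its probability is at most $\e^{-1}\Lambda^{Ck}\e^{ck}$, for some $c>0$ independent of $k$ and $\e$. For large $k$ and small $\e$, this is at most $\theta^k/4$.

\emph{Step 1: special creations.} Cut time into slices of a small fixed length $\tau<1$. A particle is \emph{special} at time $s$ if it was created in the current slice, or if another particle is within distance $\delta$ of it. A creation is special if the parent is special just before it.

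Let $\mathcal I$ be the time integral of the number of special particles. Particles created in the current slice contribute at most $\tau Bk$. Since $\mathcal N\le2Bk$, the inequality $\int\mathcal N\,ds\ge\tau k$ forces $\mathcal N(s)\ge\tau k/2T$ on a set of times of measure at least $\tau/4B$. By Lemma \ref{near} and Markov's inequality, this event is negligible. Outside it, $\mathcal I\le2B\tau k$.

The creation rate on a particle is at most $C(1+|v|)$. By the Cauchy--Schwarz inequality, the compensator $\mathcal A$ of the number $X$ of special creations then satisfies
\[
\mathcal A\le C\big(\mathcal I+\sqrt{TE\,\mathcal I}\big)\le C_2\sqrt\tau\,k,
\]
with $C_2$ independent of $\tau$. For $\lambda>1$, the variable $\lambda^Xe^{-(\lambda-1)\mathcal A}$ has expectation at most one. Taking $\lambda=\tau^{-1/2}$ gives
\[
\QQ\big(X\ge k/4,\ \mathcal I\le2B\tau k\big)\le\big(\tau^{1/8}e^{C_2}\big)^k .
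\]
We fix $\tau$ so that this is at most $\theta^k/4$ for all $k\ge1$.

\emph{Step 2: disjoint families.} We may now assume that at least $k/4$ charged particles come from creations that are not special. Put $q=\lfloor\tau k/8(T+1)\rfloor$. Some slice contains $2q$ of these creations. Their families are disjoint, because a parent created in the same slice would be special.

Call a creation \emph{hasty} if any other creation follows it within time $\delta$. By \eqref{dens}, the probability of at least $q$ hasty creations is at most $\e^{-1}\Lambda^{Ck}\delta^q$, which is negligible. Otherwise there are $q$ of our families in which no member, the founder included, comes from a hasty creation.

Consider the first contact of such a family. Suppose it is with a particle outside the family. Then it occurs at least $\delta/8R$ after the creation of the founder. Indeed, during that time nothing is created, the founder and its parent move apart, and all other particles remain at a distance greater than $\e$ from them.

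Suppose instead that the contact is between two members. There is a unique creation such that one of the two lies in the family of the new particle, while the other is the parent or descends from a later creation on the parent. This creation is not hasty, and the two particles it produces move apart. It therefore precedes the contact by at least $\delta$. In this case we replace the family by that of the new particle.

We have obtained $q$ disjoint families. The $j$-th is founded at a time $s_j$, and its first contact occurs at a time $\sigma_j\ge s_j+\delta/8R$, with a particle $p_j$ outside it.

\emph{Step 3: independent boosts.} Order these families by $\sigma_j$. Break ties either by increasing or by decreasing label. Call $j$ \emph{useful} if $p_j$ does not belong to a later family. If $p_j$ belongs to family $j'$, then $\sigma_{j'}\le\sigma_j$. So every $j$ is useful for one of the two orders, and for one of them at least $q/2$ indices are useful.

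Fix the type, the founders, the order, the useful indices and the pairs in contact. There are at most $\e^{-1}\Lambda^{Ck}$ choices. In the creation of the $j$-th founder, let $y_j\in\omega^\perp$ be the component of $w$ orthogonal to $\omega$. Fix the root and all parameters other than the $y_j$.

A change of $y_j$ alters neither $w\cdot\omega$ nor the new velocity of the parent. The parameters $w_i$ are relative velocities. So, until its first contact, the whole family $j$ is simply boosted by the change in $y_j$.

Now delete family $j$ and all later ones, keeping the deflections of the parents of their founders. The remaining trajectories depend only on the $y_i$ that come earlier in the order. They agree with the true trajectories up to time $\sigma_j$, because no deleted family has a contact before then. They include the parent of the $j$-th founder and, if $j$ is useful, the particle $p_j$. For useful $j$, the contact condition thus reads
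\[
|\gamma(u)-uy_j|\le\e\qquad\text{for some }u\ge\delta/8R .
\]
Here the path $\gamma$ depends only on the earlier $y_i$, and it is $CR$-Lipschitz up to that time. By Lemma \ref{tube}, $y_j$ lies in a set of area at most $\Lambda^C\e/\delta=\Lambda^C\e^{1/4}$.

Integrate \eqref{dens} over the $y_j$, from the last to the first, and then over the other parameters. The total is at most $\e^{-1}\Lambda^{Ck}\e^{q/8}$, which is negligible.
\end{proof}

We return to the meaning of $k$ given in Section \ref{s:hist}. Fix $A$. A complete history is \emph{admissible} if $n\le\Lambda^A$ and if, at every boundary that precedes a stop, at most $n/\sqrt\Lambda$ particles are living.

\begin{corollary}\label{sum}
For every $\theta>0$ there is $k_0$ such that, for $\e$ small, the admissible histories with a given $k\ge k_0$ have total absolute weight at most $\theta^k$. Moreover, those with $S\ge S_0$ have total absolute weight at most $Ce^{-cS_0}$.
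\end{corollary}

\begin{proof}
Choose $B$ with $C_1e^{-cB}\le\theta/3$. By Lemma \ref{weight}, we may assume $S\le Bk$. Then $k>n/\sqrt\Lambda$, so $k$ is attained at a boundary that is not followed by a stop. Just after it there are $k$ open particles.

Follow each of them, passing to an open particle whenever (R2) is applied. The $k$ lines so obtained are disjoint. Each stays in the family of its first particle, and ends in a contact, in a defect, or at time zero. If at least $k/4$ of them end without a contact, then $\zeta\le\e^{k/500}$. Otherwise at least $k/2$ particles are charged, and we apply Proposition \ref{key} with $\theta/3C_1$ in place of $\theta$.

For the last assertion, use the first one with $\theta=1/2$ when $k$ exceeds both $k_0$ and a small multiple of $S_0$. Use Lemma \ref{weight} for the other values of $k$.
\end{proof}

\section{Phase 1: Validity of the expansion}\label{s:valid}

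The remainder of the expansion involves correlation functions at positive times, for which we have no useful bound. We control it by positivity.

Suppose a threshold is given for each layer below $t_j$. At the end of a partial history reaching $t_j$, let $G$ be the final value $G_{H,J}(t_j)$. Let $G^\sharp$ be the total weight of its complete continuations that have no further stop and have fewer creations than the threshold in each layer.

\begin{proposition}\label{valid}
Let $0\le j\le L$ and $a\ge2$. There are thresholds, each a fixed power of $\Lambda$ not less than $\Lambda^{a+1}$, such that
\[
\int|\sw|\,|G-G^\sharp|\le e^{-\Lambda^a}.
\]
The integral is over the partial histories that end at $t_j$ and have at most $\Lambda^a$ creations. The root may be open or full, and stops are allowed.
\end{proposition}

\begin{proof}
We use induction on $j$, for all $a$ at once. For $j=0$ there is nothing to prove. Consider the layer $[t_{j-1},t_j]$, and put
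\[
N_0=\Lambda^{a+1},\qquad M=\Lambda^b,\qquad b=4a+9,
\]
rounded to integers.

\emph{Step 1: large clusters are rare.} The \emph{backward cluster} of a particle of the gas at time $t'$ consists of that particle and of all those linked to it by a time-ordered chain of collisions in $[t_{j-1},t']$. Follow some particles backward from $t'$, and adjoin a new particle whenever one of those already present collides with it. The result is a history of full particles in which every creation is a gain. It ends at the union of their backward clusters.

Let $\G$ be the event that no backward cluster in this layer has more than $M$ members. If $\G$ fails, consider the first collision after which some cluster is larger. That cluster has at most $2M$ members. Continue one of the two colliding particles freely up to time $t_j$, and take it as a root. Taking expectations and using \eqref{jac}, with multiplicities, we get
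\[
\PP(\G^c)\le\mu\sum_{M\le n<2M}\int\prod_{i=1}^n(w_i\cdot\omega_i)\,F_{n+1}(t_{j-1}).
\]
The integral is over a full root and $n$ gains in the layer. Apply (R5) and the induction hypothesis with exponent $b+1$. The resulting complete histories have no stops and satisfy $S\ge M$. By Corollary \ref{sum},
\begin{equation}\label{bad}
\PP(\G^c)\le e^{-cM}.
\end{equation}

\emph{Step 2: restriction to $\G$.} Let $F^\G$ and $G^\G$ be the functions associated with the restriction of $\PP$ to $\G$. The factorial moments of the number of particles satisfy $\mathbb E_\PP[N(N-1)\cdots(N-m+1)]\le(C\mu)^m$. The Cauchy--Schwarz inequality therefore gives, at any fixed time and for at most $m$ living particles,
\[
\|G_{H,J}-G^\G_{H,J}\|_{L^1}\le(Cm)^m\,\PP(\G^c)^{1/2}.
\]
Combine this with \eqref{bad} and Lemma \ref{crude}. For partial histories with at most $\Lambda^{a+2}$ creations, we may exchange $G$ and $G^\G$ at $t_j$ or at $t_{j-1}$, with a total error at most $e^{-cM}$.

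Replace $G$ by $G^\G$ at $t_j$. The identities \eqref{split} and \eqref{hier} are linear in the state, so they hold for $G^\G$. Iterate them until either $t_{j-1}$ is reached or the $N_0$-th creation in the layer occurs. For the terms of the first kind, change $G^\G$ back to $G$. Then apply (R5), unless $j=1$, and the induction hypothesis with exponent $a+2$. This produces $G^\sharp$, with errors much smaller than $e^{-\Lambda^a}$.

\emph{Step 3: the remainder.} At the $N_0$-th creation we make a stop and take absolute values. There remain $m\le\Lambda^a+N_0+1$ full particles, carrying $F_m^\G\ge0$, at some time $t'$. On $\G$, the union of $m$ backward clusters has at most $mM$ members. The construction of Step 1 and \eqref{jac} therefore give
\[
F_m^\G(t')\le\sum_{n\le mM}\int\prod_{i=1}^n(w_i\cdot\omega_i)\,F_{m+n}(t_{j-1}),
\]
where the integral is over $n$ gains in $[t_{j-1},t']$. This holds almost everywhere. Counting collisions of the gas in the same way shows that it also holds almost everywhere for the flux measure on the collision surface.

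The right side contains the unrestricted state. Apply (R5), unless $j=1$, and the induction hypothesis with exponent $a+b+2$. We obtain complete histories with $n\ge N_0$. At each boundary that precedes a stop, they have at most $\Lambda^a+1$ living particles, so they are admissible. By Corollary \ref{sum}, their total absolute weight is at most $Ce^{-cN_0}$. The sum of all the errors is less than $e^{-\Lambda^a}$.
\end{proof}

\section{Phase 2: Identification of the correction}\label{s:ident}

Apply Proposition \ref{valid} with $j=L$, $a=2$ and an open root. Up to $e^{-\Lambda^2}$ in $L^1$, the difference $F_1(t)-f(t)$ is a sum over complete histories without stops.

Choose $\eta>0$ with $C_1^{\eta\Lambda}\le\e^{-1/100}$. By Corollary \ref{sum} with $\theta=e^{-2/\eta}$, the histories with $k>\eta\Lambda$ or $S>\Lambda^2$ have total absolute weight $O(\e^2)$. For the others the thresholds play no role, and
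\begin{equation}\label{reduce}
|\sw|\le\e^{-1/100}\,\zeta\,\QQ .
\end{equation}
In this section, $X\lessapprox Y$ means $X\le\Lambda^CY$. Contacts are now counted only between living particles. Every event includes the condition that $S\le\Lambda^2$ up to the time at which it occurs. In particular, all speeds are at most $\Lambda$.

\subsection{Two independent trees}
Start two open particles at the same time, with relative position $y$ and relative velocity $w$. Let each generate its own \emph{tree} by the rules of $\QQ$, ignoring the other. Consider the event that, at some time at least $r$ after the start, living particles of different trees are within distance $2\e$. Let $p_r(w)$ be the supremum of its probability over the velocity of the first particle. Define $p_r'(w)$ in the same way, with the added requirement that a creation has occurred by that time.

\begin{lemma}\label{pair}
Uniformly in $y$ and in the starting time,
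\[
\int p_r(w)\,dw\lessapprox(\e/r)^2,\qquad \int p'_r(w)\,dw\lessapprox\e\min\{1,\e/r\}.
\]
\end{lemma}

\begin{proof}
The \emph{shape} of a tree is the list of its times, parents, parameters $(\omega_i,w_i)$ and discrete choices. Changing the initial velocity by a vector $a$, with the shape fixed, boosts the whole tree, including its internal collisions. Up to any stopping time at which $S\le\Lambda^2$, the logarithm of the density of the shape changes by $O(\Lambda^3|a|)$ for $|a|\le1$. This is read off from the rates defining $\QQ$.

At the cost of a factor $\Lambda^C$, we may therefore draw the two shapes independently from the law obtained by taking the initial velocity uniform in the ball of radius $2\Lambda$. This law does not depend on $w$. Under it, the time $u$ of the first creation has density at most $C\Lambda$.

Fix the shapes. The relative position of two given particles, a time $s$ after the start, is $-sw$ plus a $C\Lambda$-Lipschitz path independent of $w$. Lemma \ref{tube} gives the first bound. For the second, it gives $\Lambda^C\min\{1,\e/\max\{r,u\}\}^2$, which we integrate in $u$.
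\end{proof}

A creation produces a given impact vector and relative velocity at a rate at most $C\Lambda\,d\omega\,dw$. If it gives two open particles, their trees evolve independently until one of them touches a particle outside itself. Thus Lemma \ref{pair} applies at such creations, and summing over them costs a factor $\Lambda^C$.

In a tree started from one open particle, the first contact is between the two trees issuing from some such creation. It must be preceded by a further creation, because the two initial particles move apart. Hence
\begin{equation}\label{one}
\QQ(\text{a tree started from one open particle has a contact})\lessapprox\e .
\end{equation}

\subsection{The terms that are $o(\e)$}
Recall the creation $V$ and the time $s_*$ from Section \ref{s:hist}. Before $V$ there is a single living particle. We call $(s_V,s_*]$ the \emph{window}. The \emph{principal} histories are those of the following two kinds.
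\begin{enumerate}[label=(\Roman*)]
\item There is no creation $V$.
\item The window contains exactly one creation, no defect and no boundary, and all particles are dead after (R5) at $s_*$.
\end{enumerate}

\begin{proposition}\label{rest}
The $\QQ$-integral of $\zeta$ over the histories that are not principal is $\lessapprox\e^{7/6}$.
\end{proposition}

\begin{proof}
A \emph{cross contact} is a contact between the two trees issuing from $V$. Until the first one, these trees are independent. The extra check does not affect this, since with at most one creation and no cross contact there are no full particles. There are four cases.

\emph{Case 1: there is no cross contact.} Put $\zeta_i=1$ if the $i$-th tree has a contact, and $\zeta_i=\e$ otherwise. A tree with no contact has a defect or an open particle at time zero. Hence $\zeta\le\zeta_1\zeta_2$, unless the trees have open particles within distance $2\e$ of each other at time zero, in which case $\zeta\le\e$. By independence and \eqref{one}, the expectation of $\zeta_1\zeta_2$ is $\lessapprox\e^2$. In the exceptional event, either $V$ is within $\delta_*$ of time zero or Lemma \ref{pair} applies with $r=\delta_*$. Its contribution is $\lessapprox\e(\delta_*+(\e/\delta_*)^2)\lessapprox\e^{4/3}$.

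\emph{Case 2: the first cross contact occurs at least $\delta_*$ after $V$.} It is preceded by a creation. By Lemma \ref{pair}, the probability is $\lessapprox\e^2/\delta_*=\e^{7/6}$.

In the remaining cases there is a creation within time $\delta_*$ after $V$. This has probability $\lessapprox\delta_*$.

\emph{Case 3: the window also contains a second creation, a defect or a boundary.} The probability is $\lessapprox\delta_*^2=\e^{5/3}$.

\emph{Case 4: it does not, and some particles are living after $s_*$.} They are open, and there are at most three of them. If no contact follows, then $\zeta\le\e$, and the contribution is $\lessapprox\e\delta_*$. If the next contact is inside the tree of one of them, \eqref{one} gives the same bound. So suppose it is between the trees of two of them.

Assume first that neither of these two trees has had a creation. Particles that died before $s_*$ were open all their lives and had no effect on the others. If three particles were living just before $s_*$, then their hard-sphere flow has a collision after $s_*$. If only two were, then they have moved along straight lines since the creation in the window, since a pair collides at most once. In both cases the data $\xi$ of the window belong to $\mathcal E_{2\delta_*}$. The law of $\xi$ is $\lessapprox\nu$, so Lemma \ref{tail} bounds the probability by $\Lambda^C\e^2/\delta_*$.

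Finally, assume that one of the two trees has had a creation. Fix the value of $s_*$, for which there are $O(1/\delta_*)$ choices. The law of $(s_V,\xi)$ is $\lessapprox ds_V\,d\nu$. Apply \eqref{jac} to the three particles, modulo translations and boosts; the multiplicity is bounded by Lemma \ref{coll}. Their relative positions and velocities at time $s_*$ then have joint density $\lessapprox\mu^2$, and the two relative positions have size $\lessapprox\delta_*$. Integrate first over the relative velocity of the two particles concerned, using the bound for $p_0'$ in Lemma \ref{pair}. The probability is
\[
\lessapprox\delta_*^{-1}\,\mu^2\,\delta_*^6\,\e=\e^{7/6}.\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
Since $\frac76-\frac1{100}>\frac87$, Proposition \ref{rest} and \eqref{reduce} leave only the principal histories. These have $k=1$, so Lemma \ref{weight} lets us drop the restriction $S\le\Lambda^2$. Their sum $h^\e$ is the iterated Duhamel series for
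\begin{equation}\label{heq}
\begin{cases}
\partial_th^\e+v\cdot\nabla_xh^\e=Q^\e(f,h^\e)+Q^\e(h^\e,f)+\Delta+K^\e,\\
h^\e(0)=F_1(0)-f_0 .
\end{cases}
\end{equation}
Here $K^\e(t',x,v)$ is the total weight of a creation $V$ at $(t',x,v)$ followed by a window of kind (II). It vanishes when the window contains a boundary, which happens on a set of times of measure $O(\delta_*)$. Below, $O(\cdot)$ is understood with the weight $e^{-|x|-c|v|^2}$.

We compute $K^\e$ at the other times. In each of the three factors $f$, replace the time and position by $(t',x)$. By \eqref{hyp}, the error for each history is $O(\delta_*)$. The creation time ranges over an interval of length at most $3\delta_*$, so the total error is $O(\delta_*^2)$.

Put $h=f(t',x,\cdot)$. For a set $I$ of particles, let $\widetilde F_I$ be the product of the values of $h$ at the velocities reached at time $s_*$ under the hard-sphere flow of $I$. Let it be zero if there is an overlap. Form $\widetilde G_{H,J}$ from $\widetilde F$ and $h$. These functions satisfy \eqref{split} and are constant along the flow used in \eqref{hier}. At time $s_*$, they vanish if an open particle without contact is present. So $\widetilde G_{H,J}$ is exactly the sum over the continuations with no creation, no defect, and no particle living after $s_*$.

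Let particle $3$ be created on particle $1$. By \eqref{split}, the three alternatives in (R2) add up to
\[
\widetilde G_{\{2\},\{1,3\}}-h(v_1)h(v_3)\,\widetilde G_{\{2\},\emptyset}=\widetilde F_{123}-\widetilde F_{13}\,h(v_2),
\]
since $\widetilde G_{\{2\},\emptyset}=0$. The same holds with $1$ and $2$ exchanged. Rescale lengths and times by $\e$. We obtain $\e$ times the integral \eqref{Kflux}, truncated at $U=(s_*-s_V)/\e\ge2\delta_*/\e$. By Lemma \ref{flux},
\[
K^\e=\e K(f)+O(\e^2/\delta_*+\delta_*^2)=\e K(f)+O(\e^{7/6}).
\]
The excluded times contribute $O(\e\delta_*)$ to the time integral of $|K^\e-\e K(f)|$.

Taylor's formula gives $\Delta=\e Q_E(f,f)+O(\e^2)$. For the data, the expected number of centers in $B(x,\e)$ is $\frac{4\pi}3\e\rho_0(x)$, up to $C\e^2$. The expected number of pairs of centers in this ball is at most $C\e^2$. By \eqref{init} and the Bonferroni inequalities, $h^\e(0)=\e g(0)+O(\e^2)$.

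Finally, $g$ is Lipschitz in $x$, with the same weight. This follows by applying Lemma \ref{lin} to its difference quotients, using \eqref{hyp} and Lemma \ref{flux}. Replacing $Q$ by $Q^\e$ in the linear terms of \eqref{g} therefore produces an error $O(\e)$.

Thus $h^\e-\e g$ solves the linear equation in \eqref{heq}, with data $O(\e^2)$ and with a source whose time integral is $O(\e^{7/6})$. By Lemma \ref{lin}, $\|h^\e(t)-\e g(t)\|_{L^1}\le C\e^{7/6}$. All constants are uniform in $t\le T$, and the theorem follows. \qed

\appendix
\section{}

\subsection{A tube estimate}

\begin{lemma}\label{tube}
Let $\Pi\subset\R^3$ be a subspace of dimension $m\in\{2,3\}$. Let $R\ge1$ and $r\ge\e$, and let $\gamma$ be an $R$-Lipschitz path defined on a subinterval of $[r,\infty)$. Then the set of $y\in\Pi$ such that $|y|\le R$ and $|\gamma(u)-uy|\le2\e$ for some $u$ has $m$-dimensional measure at most $CR(\e/r)^{m-1}$.
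\end{lemma}

\begin{proof}
Cut the interval into pieces of length $\e/R$. If the condition holds in the piece starting at $u_i$, then $|\gamma(u_i)-u_iy|\le4\e$. So $y$ lies in a given ball of radius $4\e/u_i$. It remains to note that $\sum_i(\e/u_i)^m\le CR(\e/r)^{m-1}$.
\end{proof}

\subsection{Collisions of finitely many spheres}

\begin{lemma}\label{coll}
A system of $N$ identical hard spheres in $\R^3$ has at most $(32N^{3/2})^{N^2}$ collisions. If all speeds stay below $R$, then the sum over all collisions of the normal relative speeds is at most $N^2R$.
\end{lemma}

\begin{proof}
The first assertion is a theorem of Burago, Ferleger and Kononenko \cite{bfk}. The second is a virial estimate in the spirit of \cite{ill,den,ser}. The function $\Psi=\sum_{i<j}|x_i-x_j|$ is convex in time between collisions, and $|\Psi'|\le N^2R$. Suppose $i$ and $j$ collide with normal relative speed $a$, and put $\omega=(x_j-x_i)/\e$. Then $\Psi'$ jumps by
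\[
2a+a\sum_{l\ne i,j}\omega\cdot\Big(\frac{x_j-x_l}{|x_j-x_l|}-\frac{x_i-x_l}{|x_i-x_l|}\Big).
\]
This is at least $2a$, because the gradient of $|x|$ is monotone. Summing the jumps gives the claim.
\end{proof}

\subsection{The linearized equation}

\begin{lemma}\label{lin}
Let $0\le\e\le1$ and $0<b\le\beta$. Suppose $|h_0|\le m_0e^{-|x|-b|v|^2}$ and $|\Sigma(t)|\le m(t)e^{-|x|-b|v|^2}$. Then
\[
\partial_th+v\cdot\nabla_xh=Q^\e(f,h)+Q^\e(h,f)+\Sigma,\qquad h(0)=h_0,
\]
has a mild solution on $[0,T]$, given by its iterated Duhamel series, and
\[
|h|\le C_b\Big(m_0+\int_0^Tm\Big)e^{-|x|-b|v|^2/2}.
\]
The solution is unique among functions with a bound of this form, for any positive Gaussian exponent.
\end{lemma}

\begin{proof}
By Duhamel's formula, it suffices to treat $\Sigma=0$ with an arbitrary starting time. The terms of the series are histories with one living particle. Repeat the proof of Lemma \ref{weight} with $k=1$, with $b$ in place of $\beta$, and with the root fixed. The term with $n$ creations is bounded by $C_bm_0e^{-cn}e^{-|x|-b|v|^2/2}$. For the difference of two solutions, the same argument bounds the remainder after $n$ iterations by $Ce^{-cn}$. This gives uniqueness.
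\end{proof}

\end{document}
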